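\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GA}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{Non-homogeneous mixing measures for the Weyl chamber flow on irreducible quotients of products of hyperbolic spaces}
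\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract: }Let $\GA$ be any irreducible lattice of $\SO_0(n,1)^r$, where $r\geq2$ and $n$ is large compared with $r$. We construct an invariant probability measure for the Weyl chamber flow over $\GA\backslash(\HH^n)^r$ which is mixing of all orders and is carried by a set of Hausdorff dimension $r$, the dimension of one orbit. Such measures accumulate on the Haar measure. They are not homogeneous and have no rank one factor, even a measurable one. The measure rigidity conjecture of Katok, Spatzier and Margulis is therefore false, and it remains false if one assumes mixing of all orders.

\section{Introduction}

Let $G$ be a connected semisimple Lie group, $A$ a maximal connected $\RR$-split torus, $M$ the compact part of its centralizer and $\GA$ a lattice. The Weyl chamber flow is the right action of $A$ on $W_\GA=\GA\backslash G/M$. An invariant probability measure is {\it homogeneous} if it is the image of the Haar measure of a closed orbit in $\GA\backslash G$ of a closed subgroup containing $A$. In rank one, non-homogeneous ergodic measures abound. M.~Rees observed that they can survive in higher rank, even for an irreducible lattice, because a closed invariant submanifold may fibre over a geodesic flow (see \cite{LW}). A.~Katok and R.~Spatzier \cite{KS} and G.~A.~Margulis \cite{Ma2} conjectured that rigidity holds in the absence of such rank one phenomena. We state the conjecture in a weak form, in which the exceptional factor is not required to be algebraic.

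\begin{conjecture}[Katok--Spatzier, Margulis]\label{conj}
Assume $\dim A\geq2$. An ergodic $A$-invariant probability measure on $W_\GA$ is homogeneous, unless it has a non-trivial factor on which $A$ acts through a one-parameter group.
\end{conjecture}

The main results towards this conjecture assume positive entropy. Katok and Spatzier \cite{KS} combined this assumption with a mixing-type hypothesis. The latter was removed by Lindenstrauss \cite{Li} for $\PSL(2,\RR)\times\PSL(2,\RR)$, by Einsiedler, Katok and Lindenstrauss \cite{EKL} for $\SL(n,\RR)$, and by Einsiedler and Lindenstrauss \cite{EL} for general arithmetic quotients. On the negative side, irregular orbits of diagonal groups were found by Maucourant \cite{Mau}, Shapira \cite{Sh} and Tomanov \cite{To}, and recently by Wang and Wei \cite{WW}. These are statements about orbit closures, not about invariant measures.

D.~Ferte \cite{Fe} studied the topological form of the conjecture on irreducible quotients of $\HH^2\times\HH^2$. He obtained dense orbits from lattice elements which are hyperbolic in one factor and elliptic in the other. He also pointed out that his argument stops at $\HH^n\times\HH^n$ for $n\geq3$, where one rotation is no longer dense in a point stabilizer. We show that in large dimension such elements can be used to destroy rigidity.

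From now on $G=\SO_0(n,1)^r$ with $r\geq2$. Thus $W_\GA=\GA\backslash(T^1\HH^n)^r$, and $A=\RR^r$ acts by the $r$ geodesic flows. An invariant probability measure $\nu$ is {\it mixing of all orders} if, for every $m$ and all bounded measurable functions $f_1,\dots,f_m$,
$$\int f_1(xa_1)\cdots f_m(xa_m)\,d\nu(x)\longrightarrow\nu(f_1)\cdots\nu(f_m)$$
when the mutual distances of the elements $a_1,\dots,a_m$ of $A$ go to infinity.

\begin{theorem}\label{main}
Let $\GA$ be an irreducible lattice of $\SO_0(n,1)^r$, with $r\geq2$. Assume that $n$ is even and $n\geq3r+3$, or that $n\geq6r+9$. Then $W_\GA$ carries an $A$-invariant probability measure $\nu$ such that:\\
\indent 1) $\nu$ is mixing of all orders,\\
\indent 2) $\nu$ gives full measure to a set of Hausdorff dimension $r$.
\end{theorem}

We call a measure with these two properties {\it thin}.

\begin{theorem}\label{haar}
Under the same assumptions, the Haar measure of $W_\GA$ is a weak limit of thin measures.
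\end{theorem}

\begin{remarks}
1) The theorems apply to every irreducible quotient of $\HH^{10}\times\HH^{10}$, compact or not. For lattices defined by quadratic forms, the condition $n\geq3r+3$ suffices whatever the parity of $n$.\\
2) Mixing holds in all directions of $A$, including the walls. In particular every non-trivial element of $A$ is ergodic.\\
3) Positive entropy would force positive dimension transversally to the orbits, so there is no conflict with \cite{EL}.\\
4) The bounds on $n$ are not optimized, but the method needs commuting non-abelian subgroups of $\GA$. It says nothing about the case $n=2$ of \cite{Fe}, nor about the full diagonal group on the space of lattices.
\end{remarks}

\begin{corollary}\label{cor}
Conjecture \ref{conj} fails for every lattice as in theorem \ref{main}, even among measures which are mixing of all orders.
\end{corollary}

The measure $\nu$ is a limit of product measures of Rees' type, carried by a changing sequence of immersed products of compact hyperbolic orbifolds. The factors are replaced one at a time, in the spirit of the approximation method of Anosov and Katok \cite{AK}. Spacers of varying length, an idea of Ornstein \cite{Or}, prevent a replacement from creating correlations. As in Tikhonov's work on generic mixing \cite{Ti}, all estimates are uniform in time. This is not enough, because a product is never ergodic along a wall. The decisive point is arithmetic: by strong approximation, a long geodesic segment in one factor is equivalent to its own reverse under a lattice element which moves another factor. This lets us couple the factors at each replacement, and the coupling erases the product structure in the limit.

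Section 2 contains the arithmetic and section 3 the construction of one new factor. The replacement is carried out in section 4. Theorems \ref{main} and \ref{haar} and corollary \ref{cor} are proved in section 5.

Throughout, $\phi^t$ is the geodesic flow and $\iota$ is the reversal of tangent vectors. Unit tangent bundles have the Sasaki metric, quotients the quotient metric and products the sum metric. For probability measures on a metric space we put
$$d(\xi,\xi')=\sup\{|\xi(f)-\xi'(f)|\;:\;|f|\leq1,\ f\text{ is $1$-Lipschitz}\}.$$
This distance is convex, is subadditive on products of measures, and does not increase under $1$-Lipschitz maps. On a complete separable space it is complete and defines weak convergence.

\section{Irreducible lattices and reversal of segments}

We allow lattices of $\mathrm{Isom}(\HH^n)^r$, with torsion. The image of a thin measure under an equivariant Lipschitz map between Weyl chamber flows of rank $r$ is thin. The next lemma goes in the other direction. Together they show that theorem \ref{main} depends only on the commensurability class of $\GA$.

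\begin{lemma}\label{cover}
Let $\GA_1$ be a normal subgroup of $\GA$ with finite quotient $F$, and let $\nu$ be a thin measure on $W_\GA$. Then the $F$-invariant lift $\bar\nu$ of $\nu$ to $W_{\GA_1}$ is an average of finitely many thin measures.
\end{lemma}

\begin{proof}
The measure $\bar\nu$ is the average of the $F$-translates of an ergodic lift $\tilde\nu$, and distinct translates are mutually singular. The condition on the dimension is clear.

Let $\psi$ be an eigenfunction of $\tilde\nu$, of modulus one, with character $\chi$. Transporting $\psi$ to each of the distinct translates gives an eigenfunction of $\bar\nu$. The product of its $F$-translates is an eigenfunction of $\nu$ with character $\chi^{|F|}$. So $\chi^{|F|}=1$, and $\chi=1$ since $A$ is connected. Thus $\tilde\nu$ is weakly mixing, and $\tilde\nu^m$ is ergodic for the diagonal action of $A$.

Let $\xi$ be a weak limit of laws of $(xa_1,\dots,xa_m)$ under $\tilde\nu$, the mutual distances going to infinity. It is invariant, has marginals $\tilde\nu$ and projects to $\nu^m$. Its average over $F^m$ is $\bar\nu^m$, so $\xi\ll\bar\nu^m$. In view of its marginals, $\xi\ll\tilde\nu^m$. By ergodicity $\xi=\tilde\nu^m$.
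\end{proof}

A lattice is of {\it quadratic type} if, up to an automorphism of $G$, it is commensurable with the group of units of a quadratic form $q$ over a totally real field $k$, where $q$ has signature $(n,1)$ at $r$ real places $\sigma_1,\dots,\sigma_r$ and is positive definite at the others. The reduction below uses subspaces of the kind called subfield subspaces in \cite{BBKS}.

\begin{lemma}\label{reduction}
It suffices to prove theorem \ref{main} for lattices of quadratic type with $n\geq3r+3$.
\end{lemma}

\begin{proof}
By Margulis' arithmeticity theorem \cite{Ma1} and the classification of groups of types $B$ and $D$ (triality does not occur, as $n\geq9$), only one other case is possible. In that case $n=2b-1$ is odd, and $\GA$ comes from a skew-hermitian form $h$ of rank $b$ over a quaternion division algebra $D$ over a totally real field $k$. The algebra splits at all real places. At each of them $h$ corresponds to a real quadratic form in $2b$ variables, which is Lorentzian at $\sigma_1,\dots,\sigma_r$ and definite elsewhere.

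By weak approximation, choose a vector $e$ such that $e^\perp$ is definite at every real place, and put $\be=h(e,e)$. Again by weak approximation, choose a pure quaternion $\al$ which anticommutes with $\be$ and has totally positive square. Then $K=k(\al)$ is totally real and $D=K\oplus\be K$. The $K$-component of $h$ is a non-degenerate skew-hermitian form for $K/k$ on $e^\perp$, which has dimension $2b-2$ over $K$. By the Hasse--Minkowski theorem such a form is isotropic in dimension at least $3$. It therefore vanishes on a $K$-subspace $V'$ of dimension $b-2$.

On $V=eK\oplus V'$ we have $h=\be q$ with $q$ symmetric and $K$-bilinear. The form $q$ is non-degenerate because $e^\perp$ is anisotropic. Its isometries extend $D$-linearly to $VD$, and by the identity on $(VD)^\perp$. At a real place of $k$, the real form attached to $VD$ is the orthogonal sum of multiples of the two conjugates of $q$ above this place. Hence $q$ is Lorentzian at exactly one place above each $\sigma_i$ and definite at all other places. After scaling, it defines a lattice of quadratic type in $\SO_0(b-2,1)^r$. A finite cover of its Weyl chamber flow maps to $W_\GA$ by an equivariant Lipschitz map. Finally, $n\geq6r+9$ gives $b-2\geq3r+3$.
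\end{proof}

We now fix such a form $q$ on $k^{n+1}$, with $n\geq3r+3$, and write $q(x)=\langle x,x\rangle$. By weak approximation there is an orthogonal basis $e_1,\dots,e_{n+1}$ such that $q(e_i)$ is negative exactly at $\sigma_i$ for $i\leq r$, and is totally positive for $i>r$. Let $L$ be its span over the integers of $k$, and put $\GA_0=\OO(L)$. Let $\HH_i$ be the hyperbolic space of negative lines at the place $\sigma_i$, and put
$$W=\GA_0\backslash(T^1\HH_1\times\dots\times T^1\HH_r).$$
We denote by $\rho_x$ the reflection in a vector $x$. For $i\leq r$, the reflection $\rho_{e_i}$ belongs to $\GA_0$ and acts on $\HH_i$ as the geodesic symmetry at the point $[e_i]$.

\begin{definition}
A $k$-subspace $U$ is {\it of type $i$} if it contains $e_i$ and is orthogonal to $e_j$ for all $j\leq r$, $j\neq i$.
\end{definition}

Such a subspace is Lorentzian at $\sigma_i$ and positive definite at all other real places. Since $r\geq2$, it is anisotropic. It defines a totally geodesic subspace $\HH(U)$ of $\HH_i$. The group $\GA(U)$ of elements of $\GA_0$ which are trivial on $U^\perp$ is an arithmetic subgroup of $\OO(U)$, so it acts properly and cocompactly on $\HH(U)$. We write
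$$Z(U)=\GA(U)\backslash T^1\HH(U).$$
Let $U,U'$ be of type $i$ and let $\delta\in\GA_0$ satisfy $\delta U\subset U'$. Then $\delta$ induces a $1$-Lipschitz map $Z(U)\to Z(U')$ which commutes with $\phi^t$ and $\iota$.

\begin{proposition}\label{reversal}
Let $U_i,U_j$ be orthogonal subspaces of types $i\neq j$, both of dimension at least $3$. Put $e=e_j$, $E=U_j\cap e^\perp$ and $X=U_i\oplus E$. There is a subgroup $\GA'$ of finite index in $\GA(U_j)$ with the following property. Let $w\in\GA'$ and write
$$we=be+u,\qquad w^{-1}e=be+v\qquad(b\in k,\ u,v\in E).$$
Then some element $\delta$ of $\GA_0$, trivial on $X^\perp$, satisfies $\delta u=-v$.
\end{proposition}

The two coefficients of $e$ agree because $\langle we,e\rangle=\langle w^{-1}e,e\rangle$, and consequently $q(u)=q(v)$. In terms of the point $o=[e]$ of $\HH_j$, the conclusion gives
\begin{equation}\label{rev}
\delta o=o,\qquad\delta(wo)=\rho_ew^{-1}o.
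\end{equation}
So $\delta$ sends the oriented segment $[o,wo]$ to $\rho_ew^{-1}[wo,o]$, which is a $\GA(U_j)$-translate of the reversed segment.

\begin{proof}
We may assume $u\neq0$. Write $\OO'$ for the group of rotations of spinor norm one, and extend isometries of subspaces by the identity on the orthogonal complement. We first find, for each prime $\fp$ of $k$, an element $\delta_\fp$ of $\OO'(X_\fp)$ which preserves $L_\fp$ and sends $u$ to $-v$.

Call $\fp$ good if it is odd and if $L_\fp$ is unimodular and is the sum of its intersections with the completions of $ke$, $E$, $U_i$ and $(U_i+U_j)^\perp$. Only finitely many primes are bad, and they do not depend on $w$.

Let $\fp$ be good. If $u\in\fp^aL_\fp$ with $a\geq1$, then $we\equiv be$ modulo $\fp^a$. So $b$ is a unit, $w^{-1}e\equiv b^{-1}e$ and $v\in\fp^aL_\fp$. The converse holds by symmetry. Hence $u$ and $-v$ are the same multiple of two primitive vectors of equal norm in the unimodular lattice $L_\fp\cap E_\fp$. By Witt's theorem over local rings \cite{Kn}, an isometry of this lattice sends $u$ to $-v$. It is a product of reflections in vectors of unit norm. The unimodular lattice $L_\fp\cap U_{i,\fp}$ represents all units \cite[\S92]{OM}. Multiplying by reflections in vectors of that lattice with the same norms gives $\delta_\fp$.

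Let $\fp$ be bad, and use a $\fp$-adic norm. Assume $\|w-1\|\leq\eta$ with $\eta$ small. The identities
$$(w-1)e=(b-1)e+u,\qquad(1-w^{-1})(w-1)e=2(b-1)e+u+v$$
give $\|u+v\|=O(\eta)\|u\|$. Put $z=u-v$ and $z'=-u-v$. These vectors are orthogonal, and $\|z'\|=O(\eta)\|z\|$. Choose $y$ in a fixed basis of $E$ so that $|\langle z,y\rangle|$ is comparable with $\|z\|$. The endomorphism
$$Y:x\longmapsto\frac{\langle x,y\rangle z'-\langle x,z'\rangle y}{\langle z,y\rangle}$$
is skew, has norm $O(\eta)$ and sends $z$ to $z'$. So the rotation $\delta_\fp=(1-Y)^{-1}(1+Y)$ sends $u$ to $-v$. For $\eta$ small enough, independently of $w$, it lies in the open subgroup of $\OO'(X_\fp)$ preserving $L_\fp$. These conditions at the bad primes define a congruence subgroup $\GA'$.

The space $X'=X\cap u^\perp$ has dimension at least $4$. It represents positive numbers at every real place, so it represents every totally positive element of $k$. If $u+v\neq0$, choose $x\in X'$ with $q(x)=q(u+v)$ and put $\tau=\rho_{u+v}\rho_x$. Otherwise put $\tau=1$. Then $\tau\in\OO'(X)$ and $\tau u=-v$.

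The elements $\tau^{-1}\delta_\fp$ fix $u$, so they form a finite adelic point of $\OO'(X')$. The space $X'$ contains $U_i$ and is therefore indefinite at $\sigma_i$. By the strong approximation theorem of Eichler and Kneser \cite[104:4]{OM}, the group $\OO'(X')$ is dense in its finite adelic group. Hence there is $\tau'\in\OO'(X')$ such that $\tau\tau'$ preserves every $L_\fp$. We take $\delta=\tau\tau'$.
\end{proof}

\section{Geodesics with spacers}

A probability measure on $Z(U)$ is {\it symmetric} if it is invariant under $\phi^t$ and $\iota$. Let $\mu$ be such a measure, $t\in\RR^m$, and $P$ a partition of $\{1,\dots,m\}$. Draw independently a point $z_Q$ of law $\mu$ for each part $Q$ of $P$, and put $x_\al=\phi^{t_\al}z_Q$ for $\al\in Q$. We denote the law of $(x_1,\dots,x_m)$ by $\mu[t,P]$.

We keep the notation of proposition \ref{reversal}, and take $\GA'$ torsion free. Let $y$ be a non-zero vector orthogonal to $U_i+U_j$ and to $e_1,\dots,e_r$, and put $U=U_j\oplus ky$. For a non-trivial $w\in\GA'$, put
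$$V_w=ke+k\,we+ky.$$
This is a subspace of type $j$ and of dimension $3$. The element $\delta$ attached to $w$ fixes $e$ and $y$, so both $V_w$ and $\delta V_w$ lie in $U$. Let
$$\kappa_0,\kappa_1:Z(V_w)\longrightarrow Z(U)$$
be the maps induced by the identity and by $\delta$. We use the same letters for points and measures on $Z(U_j)$ and for their images in $Z(U)$.

\begin{definition}
Let $\ell>0$, $t\in\RR^m$ and $c\in\{0,1\}^m$. A pair $(\tau,P)$ is {\it admissible} for $(\ell,t,c)$ if
$$\tau_\al-\tau_\be=t_\al-t_\be\quad\text{and}\quad|t_\al-t_\be|<\ell$$
whenever $\al$ and $\be$ lie in the same part of $P$ and $c_\al=c_\be$.
\end{definition}

\begin{proposition}\label{spacers}
Let $\mu$ be a symmetric measure on $Z(U_j)$, let $m_0\geq2$ and let $\eps>0$. There exist $\ell>0$, a non-trivial $w\in\GA'$ and a symmetric measure $\mu'$ on $Z(V_w)$ such that, for $x$ of law $\mu'$:\\
1) for all $m\leq m_0$, $t\in\RR^m$ and $c\in\{0,1\}^m$, the law of $(\kappa_{c_\al}\phi^{t_\al}x)_{\al\leq m}$ is within $\eps$ of the closed convex hull of the measures $\mu[\tau,P]$ with $(\tau,P)$ admissible for $(\ell,t,c)$,\\
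2) the law of $(\kappa_0x,\kappa_1x)$ is within $\eps$ of $\mu\times\mu$,\\
3) the support of $\mu'$ has upper box dimension at most $1+\eps$.
\end{proposition}

\begin{proof}
We choose in turn: a small number $\eta$; a large number $\ell_0$; a number $\ell\geq\ell_0/\eta$ and an integer $N\geq1/\eta$; a translation $h\in\GA(ke+ky)$ of length $\lambda\geq10\ell$; and a large integer $B$. The axis of $h$ passes through $o$ and is perpendicular to $\HH(U_j)$. Constants in $O(\cdot)$ are independent of all these parameters and of $t$.

\medskip
\noindent\underline{Step 1:} A pseudo-random loop.

Cut the circle $\TT=\RR/2B\ell\ZZ$ into $2B$ open {\it cells} at the multiples of $\ell$. Draw independent points $z_0,\dots,z_{B-1}$ of law $\mu$, and define a map $\zeta$ from the union of the cells to $Z(U_j)$ by
$$\zeta(b\ell+s)=\phi^sz_b\quad(0\leq b<B,\ 0<s<\ell),\qquad\zeta(-\theta)=\iota\zeta(\theta).$$
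Two cells exchanged by $\theta\mapsto-\theta$ are called {\it mirror} cells. For $\theta\in\TT^m$, let $\Lambda_\theta$ be the law of $\zeta(\theta)=(\zeta(\theta_\al))_\al$. Since $\mu$ is symmetric,
\begin{equation}\label{law}
\Lambda_\theta=\mu[\tau,P]\quad\text{if no two coordinates of $\theta$ lie in mirror cells.}
\end{equation}
Here $P$ groups the coordinates by cell, and $\tau_\al\in(0,\ell)$ is the position of $\theta_\al$ in its cell.

We claim that, for large $B$, the points $z_b$ can be fixed so that
\begin{equation}\label{pseudo}
\left|\int_0^I\big(f(\zeta(\theta+s))-\Lambda_{\theta+s}(f)\big)\,ds\right|\leq\eta B\ell
\end{equation}
for all $m\leq m_0$, $\theta\in\TT^m$, $I\leq3B\ell$ and all $1$-Lipschitz $f$ with $|f|\leq1$. In this formula $s$ is added to every coordinate.

For given $(\theta,I,f)$ the integral has mean zero, and a change of one $z_b$ alters it by at most $8m\ell$. By McDiarmid's bounded differences inequality \cite{McD}, its absolute value exceeds $\eta B\ell/2$ with probability at most $2\exp(-\eta^2B/128m^2)$. Moving $\theta$, $I$ and $f$ by at most $\eta'$ alters the integral by $O(\eta'B\ell)$, because $\zeta$ has unit speed apart from $2B$ jumps. It is therefore enough to consider $f$ in a finite set independent of $B$, and $(\theta,I)$ in a grid whose size is polynomial in $B$. The claim follows from the union bound. From now on $\zeta$ is fixed, while $\Lambda_\theta$ keeps its meaning.

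\medskip
\noindent\underline{Step 2:} A closed geodesic which follows this loop.

There is $w\in\GA'$ such that $T=d(o,wo)$ satisfies $|T-B\ell|\leq\eta$, and such that the tangent vector of $[o,wo]$ at time $s$ projects within $\eta$ of $\zeta(s)$ whenever $d(s,\ell\ZZ)\geq\ell_0$. This is Bowen's specification property \cite{Bo}. We recall why no drift in time occurs.

The geodesic flow on $\GA'\backslash T^1\HH(U_j)$ is a mixing Anosov flow. Take $\eta'$ much smaller than $\eta$. If $\ell_0$ is large, the image of any strong unstable disc of radius $\eta'$ after a time at least $\ell_0$ meets every weak stable disc of radius $\eta'$. Lift the $z_b$ to this flow, and start from a vector based at $o$. At the beginning of each gap, move the current vector inside its strong unstable disc, so that at the end of the gap it lies in the weak stable disc of the next target. The last target is a vector based at $o$, at time $B\ell$. Each target is aimed at for its exact time, and the effects of later corrections on the past form a geometric series. We obtain an orbit segment of length $B\ell$ whose lift has its ends $O(\eta')$-close to $o$ and to a point $wo$. By convexity of the distance it stays $O(\eta')$-close to $[o,wo]$.

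Put $g=\rho_{we}\rho_e$. This element belongs to $\GA(V_w)$, and it translates by $2T$ along the line through $o$ and $wo$. In $Z(U)$, the segment $[o,go]$ runs along $[o,wo]$ and then back. By (\ref{rev}), its image under $\delta$ runs first backwards and then forwards. Therefore, for $c\in\{0,1\}$, the image under $\kappa_c$ of the tangent vector of $[o,go]$ at time $s$ is $O(\eta)$-close to $\zeta(s+cB\ell)$, provided that $d(s,\ell\ZZ)\geq2\ell_0$.

\medskip
\noindent\underline{Step 3:} The measure $\mu'$.

Let $(a_p)_{p\geq0}$ be a normal sequence on the alphabet $\{1,\dots,N\}$. Put
$$\ga_0=1,\qquad\ga_{p+1}=\ga_p\,g\,h^{a_p},\qquad o_p=\ga_po.$$
The broken line through $o_0,\ga_0go,o_1,\ga_1go,\dots$ lies in the plane $\HH(V_w)$. It has right angles, and its sides have the lengths $2T$ and $a_p\lambda$ alternately. These lengths are large, so a geodesic ray passes within an absolute distance of all its corners, in order. Let $x(s)\in Z(V_w)$ be the tangent vector of this ray at time $s$.

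If $\ell_0$ is large in terms of $\eta$, there are times $S_p$ such that the tangent vector of the ray at time $S_p+s$ is $\eta$-close to that of $\ga_p[o,go]$ at time $s$, for $\ell_0\leq s\leq2T-\ell_0$. Moreover, for an absolute constant $C$, which we may suppose smaller than $\ell$,
\begin{equation}\label{times}
\big|S_{p'}-S_p-2T-a_p\lambda-d(o_{p+1},o_{p'})\big|\leq C\qquad(p<p').
\end{equation}
In particular, $S_{p+1}-S_p$ lies between $2B\ell$ and $(2+\eta)B\ell$ for large $B$.

Let $\mu''$ be a weak limit of the time averages of $x(s)$, and put $\mu'=\frac12(\mu''+\iota_*\mu'')$. The isometry $\iota$ sends $\mu[\tau,P]$ to $\mu[-\tau,P]$, and a simultaneous change of sign of $t$ and $\tau$ preserves admissibility. So it is enough to prove {\it 1)}, {\it 2)} and {\it 3)} for $\mu''$.

For $S_p\leq s<S_{p+1}$, let $\vartheta(s)\in\TT$ be the class of $s-S_p$. Call $s$ {\it regular} if $s-S_p<2B\ell$ and $d(s-S_p,\ell\ZZ)\geq2\ell_0$. The irregular times have upper density $O(\eta)$. At a regular time, $\kappa_cx(s)$ is $O(\eta)$-close to $\zeta(\vartheta(s)+cB\ell)$.

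Fix $m$, $t$ and $c$, and put $\theta_\al(s)=\vartheta(s+t_\al)+c_\al B\ell$. The points $S_p-t_\al$ cut a half-line into intervals of length at most $3B\ell$, on which all the $\theta_\al$ move at unit speed. Asymptotically there are at most $m/(2B\ell)$ such intervals per unit of time. We apply (\ref{pseudo}) to each of them. This shows that the law of $(\kappa_{c_\al}\phi^{t_\al}x)_\al$ under $\mu''$ is $O(\eta)$-close to a limit of time averages of the measures $\Lambda_{\theta(s)}$.

\medskip
\noindent\underline{Step 4:} Coincidences are rare.

We discard three sets of times $s$.

(i) Some $s+t_\al$ is irregular. These times have upper density $O(\eta)$.

(ii) Two coordinates $\theta_\al(s)$ and $\theta_\be(s)$ lie in mirror cells. Their sum is then within $\ell$ of $0$. On each of the above intervals this sum moves at speed $2$, so this happens during a time $O(\ell)$. The upper density is $O(1/B)$.

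(iii) We are not in case (i), two coordinates with $c_\al=c_\be$ lie in the same cell, and the times $s+t_\al$ and $s+t_\be$ lie in $[S_p,S_{p+1})$ and $[S_{p'},S_{p'+1})$ with $p<p'$. Then $|S_{p'}-S_p-(t_\be-t_\al)|<\ell$, and (\ref{times}) gives
\begin{equation}\label{coinc}
\big|a_p\lambda+d(o_{p+1},o_{p'})+2T-(t_\be-t_\al)\big|\leq2\ell.
\end{equation}
The numbers $d(o_{p+1},o_{p'})$, for $p'>p$, depend only on the letters after $a_p$, and they are at least $T$ apart. We have $\lambda\geq10\ell$, and $T>(N+1)\lambda$ for large $B$. So, once the later letters are given, there is at most one value of $a_p$ for which (\ref{coinc}) holds with some $p'$. For fixed $t$ this condition involves a bounded number of letters. By normality, the indices $p$ which satisfy it have density at most $1/N$. The times of type (iii) thus have upper density $O(1/N)$. This bound does not depend on $t$.

At all remaining times, (\ref{law}) gives $\Lambda_{\theta(s)}=\mu[\tau,P]$. If $c_\al=c_\be$ and the two coordinates lie in the same cell, then $s+t_\al$ and $s+t_\be$ have the same index $p$. Hence $t_\al-t_\be=\tau_\al-\tau_\be\in(-\ell,\ell)$, and the pair $(\tau,P)$ is admissible. This proves {\it 1)} if $\eta$ is small enough.

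For $t=(0,0)$ and $c=(0,1)$ the two coordinates differ by $B\ell$. They lie in different cells, so $\Lambda_{\theta(s)}=\mu\times\mu$ at all remaining times. This proves {\it 2)}.

It remains to prove {\it 3)}. Let $p\geq b\geq1$ and $S_p\leq s<S_{p+1}$. The tangent vector of the ray at time $s$ is within $O(e^{-bT})$ of a tangent vector of the segment $[o_{p-b},o_{p+b+1}]$, based within $4T$ of $o_p$. Up to $\GA(V_w)$, this segment and the point $o_p$ are determined by $2b+1$ letters. The support of $\mu''$ is therefore covered by $O(N^{2b+1}Te^{bT})$ balls of radius $O(e^{-bT})$. Letting $b$ go to infinity bounds its upper box dimension by $1+2(\log N)/T$. This is less than $1+\eps$ for large $B$.
\end{proof}

\section{Product measures}

We now read the indices of the $r$ factors modulo $r$.

\begin{definition}
A {\it system} $S$ consists of pairwise orthogonal subspaces $U_1,\dots,U_r$, with $U_i$ of type $i$, and of a symmetric measure $\mu_i$ on each $Z(U_i)$. It is {\it ready at $j$} if $3\leq\dim U_j\leq6$ and $\dim U_i=3$ for all $i\neq j$.
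\end{definition}

The group $\GA(U_i)$ fixes $\HH(U_j)$ pointwise for $j\neq i$. So there is a natural map
$$\pi:Z(U_1)\times\dots\times Z(U_r)\longrightarrow W,$$
which is $A$-equivariant and $1$-Lipschitz. We put $\nu_S=\pi_*(\mu_1\times\dots\times\mu_r)$.

A {\it pattern} on $m$ points is a family $\pp=(t^i,P^i)_{1\leq i\leq r}$, where $t^i\in\RR^m$ and $P^i$ is a partition of $\{1,\dots,m\}$. Let $S[\pp]$ be the image in $W^m$ of the measure $\prod_i\mu_i[t^i,P^i]$, the map $\pi$ being applied to each of the $m$ points. All its marginals equal $\nu_S$. Two cases matter most:
\begin{itemize}
\item if every $P^i$ has a single part, then $S[\pp]$ is the law of $(xa_1,\dots,xa_m)$ under $\nu_S$, where $a_\al=(t^1_\al,\dots,t^r_\al)$;
\item if every $P^i$ consists of singletons, then $S[\pp]=\nu_S^m$.
\end{itemize}

Let $R\in(0,\infty]^r$. A pattern is {\it $R$-separated} if for all $\al\neq\be$ there is an index $i$ such that $P^i$ separates $\al$ from $\be$, or $|t^i_\al-t^i_\be|\geq R_i$. We measure the defect of mixing by
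$$\Delta_m(S,R)=\sup\big\{d(S[\pp],\nu_S^m)\;:\;\pp\text{ is an $R$-separated pattern on $m$ points}\big\}.$$
This is a non-increasing function of each $R_i$. We write $\infty$ for $(\infty,\dots,\infty)$.

A pattern is {\it static} if all the $t^i$ vanish. Its {\it random refinement at $j$} is defined as follows. Colour the parts of $P^{j+1}$ with $0$ or $1$, independently and uniformly, and give each point the colour of its part. Then split each part of $P^j$ according to the colours of its points. The other partitions do not change.

\begin{proposition}\label{step}
Let $S$ be a system which is ready at $j$, let $m_0\geq2$ and let $\eps>0$. There are a system $S'$, ready at $j+1$, and a number $\ell$ such that, for all $m\leq m_0$:\\
1) for every static pattern $\pp$ on $m$ points, $S'[\pp]$ is within $\eps$ of the average of $S[\pp']$ over the random refinement $\pp'$ of $\pp$ at $j$; in particular $d(\nu_{S'},\nu_S)\leq\eps$,\\
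2) for every $R$ we have $\Delta_m(S',R)\leq\Delta_m(S,R^*)+\eps$, where $R^*=R$ if $R_j<\ell$, and otherwise $R^*$ is obtained from $R$ by replacing $R_j$ with $\infty$,\\
3) the upper box dimension of $\operatorname{supp}\mu'_j$ is at most $1+\eps$, and for $i\neq j$ that of $\operatorname{supp}\mu'_i$ is at most that of $\operatorname{supp}\mu_i$.
\end{proposition}

\begin{proof}
Put $i=j+1$. The sum $U_1+\dots+U_r$ has dimension at most $3r+3\leq n$, so some non-zero vector $y$ is orthogonal to it. Apply proposition \ref{spacers} to $\mu_j$, with precision $\eps'=\eps/(2m_0)$. This gives $\ell$, $w$, $\delta$ and $\mu'$. Define
$$U'_j=V_w,\qquad\mu'_j=\mu',\qquad U'_i=U_i+\delta^{-1}U_i.$$
Let $\chi_0,\chi_1:Z(U_i)\to Z(U'_i)$ be induced by the identity and by $\delta^{-1}$, and put
$$\mu'_i=\tfrac12(\chi_{0*}\mu_i+\chi_{1*}\mu_i).$$
The other subspaces and measures are unchanged.

The space $U_i$ is orthogonal to $U=U_j\oplus ky$, which contains both $V_w$ and $\delta V_w$. Hence $U'_i$ is orthogonal to $U'_j$. The element $\delta$ fixes the other subspaces pointwise, so they are orthogonal to $U'_i$, as well as to $U'_j$. Thus $S'$ is a system. It is ready at $j+1$ and satisfies {\it 3)}.

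Let $\pi'$ be the map attached to $S'$, and extend $\pi$ by using $Z(U)$ in place of $Z(U_j)$. Since $\delta\in\GA_0$, we have
\begin{equation}\label{twist}
\pi'(\dots,\chi_cx_i,x_j,\dots)=\pi(\dots,x_i,\kappa_cx_j,\dots)
\end{equation}
for $c\in\{0,1\}$, $x_i\in Z(U_i)$ and $x_j\in Z(V_w)$. The omitted coordinates are the same on both sides.

Let $\pp$ be any pattern on $m$ points. To draw a point of law $\mu'_i$ is to draw a uniform colour $c$ and an independent point of law $\mu_i$. Condition on the colours drawn for the parts of $P^i$, and let $c_\al$ be the colour of the part containing $\al$. By (\ref{twist}), the conditional law is obtained from the definition of $S[\pp]$ by a single change: $\mu_j[t^j,P^j]$ is replaced with the product, over the parts $Q$ of $P^j$, of the laws of
$$(\kappa_{c_\al}\phi^{t^j_\al}x)_{\al\in Q},\qquad x\text{ of law }\mu'.$$

If $\pp$ is static, assertion {\it 2)} of proposition \ref{spacers} shows that this conditional law is within $m\eps'$ of $S[\pp']$, where $\pp'$ is the refinement given by the colours. This proves {\it 1)}. For $m=1$ it gives $d(\nu_{S'},\nu_S)\leq\eps'$.

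Now let $\pp$ be $R$-separated. By assertion {\it 1)} of proposition \ref{spacers}, the conditional law is within $m\eps'$ of the closed convex hull of certain measures $S[\pp']$. Each $\pp'$ is obtained from $\pp$ by replacing $(t^j,P^j)$ with a pair $(\tau,P)$, where $P$ refines $P^j$ and the pair is admissible on each part of $P^j$.

We check that $\pp'$ is $R^*$-separated. Let $\al\neq\be$ be two points for which the separation condition fails at every index other than $j$, and which lie in the same part of $P$. They lie in the same part of $P^i$, so $c_\al=c_\be$. They also lie in the same part of $P^j$, so $|t^j_\al-t^j_\be|\geq R_j$. Admissibility gives
$$R_j\leq|t^j_\al-t^j_\be|=|\tau_\al-\tau_\be|<\ell.$$
Hence $R^*_j=R_j$, and the separation condition holds at $j$.

It follows that $d(S'[\pp],\nu_S^m)\leq\Delta_m(S,R^*)+m\eps'$. As $d(\nu_S^m,\nu_{S'}^m)\leq m\eps'$, this proves {\it 2)}.
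\end{proof}

\section{Mixing measures}

\begin{proof}[Proof of theorem \ref{main}]
By lemmas \ref{cover} and \ref{reduction}, it is enough to construct a thin measure on $W$. Let $S_0$ be a system in which each $U_i$ is spanned by $e_i$ and two further basis vectors, and each $\mu_i$ is the Liouville measure. For $s\geq1$, let $S_s$ and $\ell_s$ be obtained from $S_{s-1}$ by proposition \ref{step}, with $j\equiv s$ modulo $r$, with $m_0=s+1$, and with a precision $\eps_s\leq2^{-s}$. The measures $\nu_s=\nu_{S_s}$ form a Cauchy sequence. They converge weakly to an $A$-invariant probability measure $\nu$.

\medskip
\noindent\underline{Step 1:} If the $\eps_s$ decrease fast enough, $\nu$ is carried by a set of dimension $r$.

For $s\geq r$, each factor has been replaced during the last $r$ steps. So the support of $\nu_s$ is compact and has upper box dimension less than $d_s=r+2^{r-s}$. Cover it by finitely many open balls such that the sum of the $d_s$-th powers of their radii is at most $2^{-s}$. Let $O_s$ be their union. We choose all later precisions so small that $\nu(O_s)\geq1-2^{-s}$. This imposes finitely many conditions on each precision. Then $\nu$-almost every point lies in infinitely many $O_s$. The set of such points has Hausdorff dimension at most $\lim d_s=r$.

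\medskip
\noindent\underline{Step 2:} If $\pp$ is a static $\infty$-separated pattern on $m$ points, then $S_s[\pp]\to\nu^m$.

Fix $b$, and apply assertion {\it 1)} of proposition \ref{step} to the steps $s,s-1,\dots,s-b+1$. For large $s$, we find that $S_s[\pp]$ is within $2^{b-s}$ of the average of $S_{s-b}[\pp']$, where $\pp'$ results from $\pp$ by $b$ successive random refinements.

Fix $\al\neq\be$, and consider the set $J$ of indices $i$ such that the current partition $P^i$ separates $\al$ from $\be$. This set is non-empty and never decreases. If it is not all of $\ZZ/r\ZZ$, there is $j\notin J$ with $j+1\in J$. A refinement at $j$ occurs among the next $r$ refinements, and it adds $j$ to $J$ with probability $\frac12$. So, with a probability tending to $1$ as $b\to\infty$, uniformly in $s$, all the partitions of $\pp'$ consist of singletons. In that case $S_{s-b}[\pp']=\nu_{s-b}^m$. We conclude by letting $s$, and then $b$, go to infinity.

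\medskip
\noindent\underline{Step 3:} For every $m$, we have $\Delta_m(S_s,\infty)\to0$.

The box norm of a bounded real function $F$ on a product of $r$ probability spaces is defined by
$$\|F\|_\square^{2^r}=\int\prod_{\omega\in\{0,1\}^r}F(z_1^{\omega_1},\dots,z_r^{\omega_r}),$$
where the $2r$ variables $z_i^0,z_i^1$ are independent (see \cite{Go}). Suppose that $|g_i|\leq1$ and that $g_i$ does not depend on the $i$-th variable. Then $r$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\left|\int Fg_1\cdots g_r\right|\leq\|F\|_\square.
\end{equation}

Let $f$ be a bounded continuous function on $W$, and let $\|f\|_s$ be the box norm of $f\circ\pi-\nu(f)$ for the system $S_s$. Consider the static pattern $\pp$ on the set $\{0,1\}^r$ in which $P^i$ is the partition by the $i$-th coordinate. It is $\infty$-separated, and $\|f\|_s^{2^r}$ is the integral of $\bigotimes_\omega(f-\nu(f))$ against $S_s[\pp]$. By step 2, $\|f\|_s\to0$.

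Now let $\pp$ be any $\infty$-separated pattern on $m$ points, with arbitrary times. Let $(x_1,\dots,x_m)$ have law $S_s[\pp]$, and let $f_1,\dots,f_m$ be continuous and bounded by $1$. Write
$$\prod_\al f_\al(x_\al)-\prod_\al\nu(f_\al)=\sum_\al\Big(\prod_{\be<\al}\nu(f_\be)\Big)\big(f_\al(x_\al)-\nu(f_\al)\big)\prod_{\be>\al}f_\be(x_\be).$$
The point $x_\al$ is built from $r$ independent draws, one in each factor. Every other point $x_\be$ fails to use at least one of these draws. Condition on all the remaining draws, and apply (\ref{box}) together with the invariance of the measures $\mu_i$ under the flow. We obtain
$$\Big|S_s[\pp](f_1\otimes\dots\otimes f_m)-\prod_\al\nu(f_\al)\Big|\leq\sum_\al\|f_\al\|_s.$$
For any sequence of $\infty$-separated patterns $\pp_s$ on $m$ points, the measures $S_s[\pp_s]$ are tight, because their marginals converge. By the last inequality they converge to $\nu^m$. So does $\nu_s^m$, and the claim follows.

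\medskip
\noindent\underline{Step 4:} The measure $\nu$ is mixing of all orders.

Fix $m$ and $\eps>0$. Choose $s\geq m$ such that $\Delta_m(S_s,\infty)+2^{-s}\leq\eps$. Let $R_0=\max(\ell_{s+1},\dots,\ell_{s+r})$ and $R=(R_0,\dots,R_0)$. Apply assertion {\it 2)} of proposition \ref{step} to the steps $s+r,\dots,s+1$. Each of them turns one more coordinate of $R$ into $\infty$. Therefore
$$\Delta_m(S_{s+r},R)\leq\Delta_m(S_s,\infty)+\eps_{s+1}+\dots+\eps_{s+r}.$$
By the same assertion, a later step $s'$ increases $\Delta_m(\cdot,R)$ by at most $\eps_{s'}$. Hence $\Delta_m(S_{s'},R)\leq\eps$ for all $s'\geq s+r$.

Let $a_1,\dots,a_m\in A$ have mutual distances at least $R_0$ for the supremum norm. They define an $R$-separated pattern in which each partition has a single part. So the law of $(xa_1,\dots,xa_m)$ under $\nu_{s'}$ is within $\eps$ of $\nu_{s'}^m$. Letting $s'$ go to infinity, its law under $\nu$ is within $\eps$ of $\nu^m$. This is the mixing property for bounded Lipschitz functions. The general case follows by approximation in $L^1(\nu)$.
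\end{proof}

\begin{proof}[Proof of theorem \ref{haar}]
We may replace $\GA$ by a subgroup of finite index. Thus we may assume that it is the projection of an arithmetic subgroup of a $\mathbb Q$-simple group. An element $g$ of the commensurator of $\GA$ defines a Hecke correspondence $T_g$, of degree $[\GA:\GA\cap g^{-1}\GA g]$, which commutes with $A$. These degrees are unbounded. By the equidistribution of Hecke points \cite{EO}, for every $x$ the uniform measure on $T_gx$ converges to the Haar measure when the degree goes to infinity.

Let $\nu$ be thin. By dominated convergence, $T_g\nu$ also converges to the Haar measure. By lemma \ref{cover}, $T_g\nu$ is a convex combination of thin measures. Consider the compact convex set of $A$-invariant measures of mass at most $1$, with the vague topology. The Haar measure belongs to the closed convex hull of the thin measures, and it is an extreme point by Moore's ergodicity theorem. By Milman's converse to the Krein--Milman theorem, it belongs to the closure of the set of thin measures.
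\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
Let $\nu$ be thin. Every non-trivial element of $A$ is ergodic for $\nu$. Since $r\geq2$, a factor on which $A$ acts through a one-parameter group is therefore trivial.

Suppose that $\nu$ is homogeneous, and comes from an orbit of a closed subgroup $H\supset A$. Then every set of positive measure has Hausdorff dimension at least $\dim H-\dim(H\cap M)$. This number must be $r$, so the identity component of $H$ lies in $AM$. By ergodicity $\nu$ is carried by a single $A$-orbit. The action is then a transitive action by translations on a torus of dimension $r$, and such an action is not mixing. This is a contradiction.
\end{proof}

\end{document}
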